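\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introtheorem}{Theorem}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\EU}{\operatorname{EU}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Es}{\mathcal E^{\infty}}
\newcommand{\Et}{\mathcal E^{0}}

\title[Smooth and topological extendable mapping classes]{Smooth and topological extendable mapping classes of knotted surfaces in $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\ge1$ we construct a smooth closed oriented surface of genus $g$ in the standard $S^4$ with a mapping class that is induced by a homeomorphism of $S^4$ but by no diffeomorphism. Its smooth extendable subgroup has index at least $2^g g!$ in the topological one. For $g=1$ the two groups are exactly $\Z/2$ and $\Z/4$. The construction also gives, in every positive genus, arbitrarily large families of topologically isotopic surfaces in $S^4$ with pairwise nondiffeomorphic complements. In particular, $S^4$ contains exotically knotted tori. The smooth obstruction is a mod two $\mathrm{Pin}^-(2)$-monopole invariant, applied in an infinite cover of the complement. The homeomorphisms come from an arithmetic cancellation argument over a binary dihedral group.
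\end{abstract}
\maketitle

\section{Introduction}

A smooth closed oriented surface $\Sigma$ in an oriented four-manifold has two extendable subgroups,
\[
\Es(\Sigma)\subseteq\Et(\Sigma)\subseteq\Mod(\Sigma).
\]
They consist of the mapping classes induced by orientation-preserving ambient diffeomorphisms and homeomorphisms, respectively. Extendable classes are the subject of Problem~4.39 of the K3 list \cite{K3}. For the unknotted surface in $S^4$, Montesinos \cite{Mon} and Hirose \cite{Hir} identified $\Es$ with the stabilizer of the Rokhlin form. Niu studied how rim surgery cuts this group down \cite{Niu1}, and then used iterated rim surgery to make both groups trivial \cite{Niu2}. The obstructions in these papers come from spin structures and from the fundamental group with its peripheral data. They apply to homeomorphisms as well as diffeomorphisms, so they cannot separate $\Es$ from $\Et$.

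In larger four-manifolds the two groups can differ. Baykur and Sunukjian \cite{BS} proved this by combining the rim surgery of Fintushel and Stern \cite{FS} with relative Seiberg--Witten invariants. Their surfaces have simply connected or finite cyclic complement groups, so they are homologically essential and do not lie in $S^4$.

The question is closely tied to exotic knotting, since a class in $\Et\setminus\Es$ gives two parametrizations of one surface that are topologically but not smoothly equivalent. Exotic nonorientable surfaces in $S^4$ were found by Finashin, Kreck and Viro \cite{FKV}, and exotic projective planes by Miyazawa \cite{Miy}. A smoothly knotted $2$-sphere with infinite cyclic group has recently been announced \cite{OAI}; nothing below depends on that work. Exotic spheres do not by themselves give examples of positive genus, because adding a trivial handle can erase the difference between two smooth surfaces.

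We show that the two extendable subgroups differ in $S^4$, in every genus in which there are mapping classes to extend.

\begin{introtheorem}\label{thm:main}
For every $g\ge1$ there is a smooth closed oriented surface $\Sigma\subset S^4$ of genus $g$ with
\[
[\Et(\Sigma):\Es(\Sigma)]\ge 2^g\,g!.
\]
For $g=1$ it can be chosen so that
\[
\Et(\Sigma)=\left\langle\begin{pmatrix}0&-1\\1&0\end{pmatrix}\right\rangle\cong\Z/4,
\qquad
\Es(\Sigma)=\{\pm I\}.
\]
\end{introtheorem}

The same construction gives exotic unparametrized surfaces in every positive genus.

\begin{introtheorem}\label{thm:exotic}
For every $g\ge1$ and every $n$ there are $n$ smooth closed oriented surfaces of genus $g$ in $S^4$ that are topologically isotopic and whose complements are pairwise nondiffeomorphic.
\end{introtheorem}

Throughout, $S^4$ has its standard smooth structure. Our surfaces are satellites. We start with a surface whose complement is aspherical and insert $2$-knots $K_r$ along pushoffs of curves on it. The knot $K_r$ is built from the lens space $L(p,r)$ for a fixed large prime $p$. Two facts drive the proof.

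First, a diffeomorphism of complements remembers $\pm r$ for each inserted knot (Proposition~\ref{prop:smooth}). The invariant we use is defined only when certain twisted cohomology groups vanish. This cannot happen for a finite cover of a genus-$g$ complement, whose Euler characteristic is a positive multiple of $2g$. We therefore pass to an infinite cover that unwraps the aspherical part, and embed its compact subsets in closed manifolds on which the invariant is defined.

Second, the knots $K_r$ fall into at most $2^{75}$ topological types (Proposition~\ref{prop:top}). As $p$ is larger than this, two smoothly distinct ones are topologically equivalent. The argument is a pigeonhole argument and does not identify the pair.

Several ingredients come from earlier work. The equations are Nakamura's $\mathrm{Pin}^-(2)$-monopole equations \cite{Nak}, and our invariant records relative signs of the degree used by Miyazawa \cite{Miy} and Baraglia \cite{Bar}. Its evaluation by eta invariants is in the spirit of \cite{BG}. The topological argument uses the stable classification and cancellation methods of \cite{CS,Kre,HK}. It was motivated by Pao's observation that spinning a lens space $L(p,r)$ forgets $r$ \cite{Pao}. The aspherical torus lies in one of Nash's homotopy spheres \cite{Nash}, which Akbulut proved standard \cite{Akb}. The idea of looking there was suggested by the preprint \cite{Asp} on surface knots with aspherical complements, and no novelty is claimed for that torus.

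\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} fixes the satellite convention, the group $G$ and the prime $p$. Section~\ref{sec:construction} constructs the knots $K_r$ and the aspherical surfaces. Section~\ref{sec:smooth} gives the smooth obstruction, and Section~\ref{sec:top} the topological equivalence. Section~\ref{sec:proofs} proves the two theorems and records a consequence.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Satellite convention}

Every loop on an oriented surface $\Sigma\subset S^4$ has a \emph{pushoff} that is null-homologous in the complement. Homeomorphisms of pairs carry pushoffs to pushoffs, up to homotopy.

Let $\eta\subset S^4\setminus\Sigma$ be an oriented circle, framed so that $S^4=\nu\eta\cup(S^2\times D^2)$ is the standard decomposition. Let $K$ be an oriented $2$-knot. Replace $\nu\eta$ by the exterior of $K$, matching $\eta$ with the meridian. The ambient manifold is again $S^4$, and the new surface is canonically identified with $\Sigma$. We call $(\eta,K)$ a \emph{marker}. Several markers can be inserted at once, since disjoint circles in $S^4$ form an unlink.

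\subsection{The group and the prime}

We need a prime $p>2^{87}$ such that $\ell=(p-1)/2$ and $(\ell-1)/2$ are also prime. Take
\[
p=2^{16}\cdot2759832934171386593520-1,
\]
the last term of Wr\'oblewski's Cunningham chain of length $17$ \cite{Wei}. Note that $p\equiv7\pmod 8$. Let
\[
G=\langle c,z,x\mid c^p=z^4=[c,z]=1,\ x^2=z^2,\ xcx^{-1}=c^{-1},\ xzx^{-1}=z^{-1}\rangle .
\]
This is the binary dihedral group $\Z/p\rtimes Q_8$, with $Q_8=\langle z,x\rangle$. Its only involution is the central element $h=z^2$. Let $\varepsilon:G\to\{\pm1\}$ be the character with kernel $\langle c,z\rangle$.

Put $\zeta=e^{2\pi i/p}$ and $F=\Q(\zeta+\zeta^{-1})$. Let $\mathcal O$ be the ring of integers of $F$, let $\mathfrak p$ be its prime over $p$, and put $R=\mathcal O\otimes\Z_2$. Since $[F:\Q]=\ell$ is prime, $2$ is inert in $F$. Since $p\equiv7\pmod8$, we have $\Z[\zeta]\otimes\Z_2=R\times R$, and complex conjugation exchanges the factors.

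\begin{lemma}\label{lem:units}
For every $t\in R$ and every square $\rho\in\mathbb F_p^\times$ there is $v\in\mathcal O^\times$ with $v\equiv1+2t\pmod4$ and $v^2\equiv\rho\pmod{\mathfrak p}$.
\end{lemma}

\begin{proof}
Estes \cite{Est} proved that $\Q(\zeta)$ has odd class number if $\ell$ is prime and $2$ is inert in the real subfield of the $\ell$-th cyclotomic field. This applies because $(\ell-1)/2$ is prime. Hence $F$ has odd narrow class number. A unit that is a square modulo $4$ is therefore a square, since adjoining its square root is unramified at all finite primes.

The groups $\mathcal O^\times$ and $(R/4)^\times$ both have $2^\ell$ square classes, so every square class modulo $4$ contains a unit. Raising to the odd power $2^\ell-1$ gives the first congruence. Cyclotomic units realize every nonzero residue modulo $\mathfrak p$, and their $2(2^\ell-1)$-th powers are $1$ modulo $4$. As $4(2^\ell-1)$ is prime to $\ell$, multiplying by one of these powers gives the second congruence.
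\end{proof}

\section{The knots and the surfaces}\label{sec:construction}

\subsection{The $2$-knots $K_r$}

Let $r\in\Z/p$ with $r\ne0,\pm2$. Write $S^3_r$ for the unit sphere in $\mathbb C^2$ with the action
\[
c(w_1,w_2)=(\zeta^rw_1,\zeta w_2),\qquad z(w_1,w_2)=(w_1,-w_2),\qquad x(w_1,w_2)=(\bar w_1,\bar w_2).
\]
The quotient orbifold $B_r$ is a $3$-sphere, singular of order two along a theta-curve. The points $y_j=(e^{\pi ij/p},0)$, $j\in\Z/2p$, lie over its two vertices. They form the orbits of $y_0$ and $y_p$, and these two points have stabilizer $Q_8$. The \emph{$x$-edge} is the image of the fixed circle of $x$, which passes through $y_0$ and $y_p$.

Remove small balls about the $y_j$, and take the circle bundle with Euler number $(-1)^j$ on the $j$-th boundary sphere. Capping its boundary with $4$-balls gives a closed simply connected manifold $\Omega_r$. It has a circle action whose fixed points we again call $y_j$. Orient $\Omega_r$ so that the weights at $y_0$ are $(1,1)$.

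Choose a connection with invariant curvature. The lifts of $G/\langle h\rangle$ that preserve it form a central extension by $S^1$. The extension is nontrivial, because the lifts of $x$ and $z$ anticommute near $y_0$. Since $H^2(G/\langle h\rangle;S^1)=\Z/2$, it is $(G\times S^1)/\langle(h,-1)\rangle$. So $G$ acts on $\Omega_r$, commuting with the circle, and $h$ is the half-turn. A nontrivial element with a fixed point in $S^3_r$ has $h$ as a power, so the action is free away from the $y_j$.

Let $O_r$ be the quotient by $G$ of $\Omega_r$ with the $4$-balls removed. Then $\pi_1(O_r)=G$, and $\partial O_r$ consists of two oppositely oriented copies of $S^3/Q_8$. The circle action fibers $O_r$ over $S^2\times[0,1]$ with three exceptional strands. By the light bulb trick we may assume that the $x$-edge is vertical. The strands then form a pure $2$-string tangle together with a separate vertical third strand, and they miss $\Delta\times[0,1]$ for a disk $\Delta$ next to the third strand.

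Append the braid $\sigma_1\sigma_2$ and close up the base to $S^2\times S^1$. The normalizer of $Q_8$ in $SU(2)$ cyclically permutes the exceptional fibers of $S^3/Q_8$, so this gluing lifts to the boundary of $O_r$. We obtain a closed oriented $4$-manifold $M_r$ with a circle action. Let $t\subset M_r$ be a section over the core of $\Delta\times S^1$, framed by the circle action and the product structure. Put
\[
E_r=M_r\setminus\nu t,\qquad X_r=O_r\setminus\nu t .
\]
The part of $O_r$ over $(S^2\times\{0,1\})\cup(\Delta\times[0,1])$ is independent of $r$, and we make all choices there independently of $r$. Thus the boundaries $\partial X_r$ are identified with one another. A homeomorphism $X_r\to X_{r'}$ rel boundary induces a homeomorphism $E_r\to E_{r'}$ rel boundary.

Since $t$ runs parallel to the $x$-edge, the image of $\pi_1(\partial X_r)$ in $G$ is $Q_8$, and
\begin{equation}\label{eq:group}
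\pi_1(E_r)=\pi_1(M_r)=\langle G,t\mid tqt^{-1}=\theta(q),\ q\in Q_8\rangle ,
\end{equation}
where $\theta$ has order three. Hence $H_1(M_r)=\Z\langle t\rangle$. As $\chi(M_r)=0$, the manifold $M_r$ is a homology $S^1\times S^3$, and in particular it is spin. Its finite cyclic covers are rational homology $S^1\times S^3$'s. The only involution in \eqref{eq:group} is the central element $h$.

\begin{lemma}\label{lem:standard}
Surgery on $t$ turns $M_r$ into $S^4$. Thus $E_r$ is the exterior of a $2$-knot $K_r\subset S^4$ with meridian $t$.
\end{lemma}

\begin{proof}
The part of $M_r$ over $V=\Delta\times S^1$ is $S^1\times V$. Let $V'$ be the solid torus with the same boundary and with meridian and longitude exchanged. Surgery on the core of $\{1\}\times V$ in $S^1\times V$, and surgery on the core of $\{1\}\times V'$ in $S^1\times V'$, give the same manifold rel boundary. It is the twin of \cite{Mon}, two copies of $S^2\times D^2$ plumbed at two points. So our manifold is also obtained by surgery on a circle $\mu$ in
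\[
M'=(M_r\setminus S^1\times V)\cup(S^1\times V').
\]

The manifold $M'$ fibers over $S^3$, with exceptional fibers of order two over the closure $k$ of our $3$-string tangle. There is only one such fibration, namely the mapping torus of the covering involution of the double branched cover of $k$. By Zeeman \cite{Zee}, it is the result of surgery on the $2$-twist spin of $k$. The meridian is an exceptional fiber $m$, and $m^2$ is the regular fiber.

The circle $\mu$ projects to the axis of the closed tangle. In the orbifold group the axis is the product $m_1m_2m_3$ of the meridians of the three strands, read next to the crossing $\sigma_2$. The third strand takes part in no other crossing, so $m_2=m_3$ and the product equals $m_1$. Thus $\mu$ is conjugate to a power of $m$. The surgered manifold has $H_1=0$, so $\mu$ is homotopic, and hence isotopic, to $m^{\pm1}$. We obtain either $S^4$ or the Gluck twist on a twist-spun knot, which is $S^4$ by Gordon \cite{Gor}.
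\end{proof}

\subsection{Surfaces with aspherical complement}

Let $P$ be a one-holed torus with curves $a,b$ meeting once. Let $a^*,b^*$ be disjoint dual arcs, so that $a^*$ meets $a$ once and misses $b$, and conversely for $b^*$. Put $\psi=t_at_b$, the monodromy of the trefoil.

Let $W$ be obtained from $P\times P$ by cutting along $P\times a$ and regluing by $\psi$ on the first factor. Define $W'$ in the same way with the factors exchanged. Both are $P$-bundles over $P$ with boundary $\partial(P\times P)$. Put
\[
\mathcal S=W\cup_\partial(-W'),\qquad T=\partial P\times\partial P\subset\mathcal S,
\]
and let $\alpha,\beta\subset T$ be the two circle factors.

\begin{lemma}\label{lem:torus}
\begin{enumerate}[label=(\roman*)]
\item $\mathcal S$ is diffeomorphic to $S^4$.
\item The class $(\alpha,\beta)\mapsto(\beta,\alpha^{-1})$ lies in $\Es(T)$.
\item The group $\pi_1(\mathcal S\setminus T)$ has a quotient in which the pushoff of $\alpha$ is trivial and the pushoff of $\beta$ has infinite order. The same holds with $\alpha$ and $\beta$ exchanged.
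\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $\psi_*-1$ is invertible, $H_1(\mathcal S)=0$. Define $\mathcal S_1$ like $\mathcal S$, but with monodromy $t_a$ in place of $\psi$ in $W'$. Then $\mathcal S$ is obtained from $\mathcal S_1$ by a surgery on the torus $a\times b$ that kills $b$ times a meridian.

The double of $P\times b^*$ is a copy of $\#_2S^1\times S^2$ in $\mathcal S_1$. Cut along it and cap off with $1$-handlebodies. This replaces the second factor $P$ by an annular neighborhood of $a$. Rotation of the annulus is a free circle action on the result, and its quotient is the open book $(P,\psi)=S^3$. So the result is $S^1\times S^3$. Hence $\mathcal S_1$ is obtained from $S^1\times S^3$ by attaching, in dimension five, one $1$-handle and two $2$-handles. The belt spheres of the $2$-handles are the doubles of $a^*\times b^*$ and $b^*\times b^*$.

The first belt sphere meets the surgery torus once. A neighborhood of their union is the complement of a wedge $a\vee b$ in $T^2\times S^2$. Surgery on the sphere turns this neighborhood into a $1$-handlebody. The torus surgery turns it into the complement of $a\vee b$ in $S^1\times S^3$, where $a$ is a generator and $b$ is trivial. That complement is a $1$-handlebody surgered along $b$, and the two $1$-handlebodies agree rel boundary by \cite{LP}. So the torus surgery deletes the first $2$-handle and adds a $2$-handle along $b$. The new handle cancels the $1$-handle. Thus $\mathcal S$ is obtained from $S^1\times S^3$ by surgery on one circle. The circle generates $H_1$, so $\mathcal S=S^4$.

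(ii) Let $\kappa$ be the elliptic involution of $P$. It commutes with $\psi$ and reverses the coorientation of $a$. Let $\varrho_0$ be a reflection that reverses $a$ and preserves $b$, and put $\varrho=t_a\varrho_0$. Then $\varrho\psi\varrho^{-1}=\psi^{-1}$, and $\varrho$ preserves the coorientation of $a$. So $\kappa\times\varrho$ induces diffeomorphisms of both $W$ and $W'$. It reverses the orientation of $\mathcal S$ and sends $(\alpha,\beta)$ to $(\alpha,\beta^{-1})$. Exchanging the factors swaps $W$ and $W'$, reverses the orientation of $\mathcal S$, and swaps $\alpha$ and $\beta$. Compose the two maps.

(iii) The complement of $T$ consists of $W$ and $W'$ glued along the two open faces $\operatorname{int}P\times\partial P$ and $\partial P\times\operatorname{int}P$. Both faces are $\pi_1$-injective on both sides. Killing $\alpha$ caps off the first factor. The edge groups become $\Z^2\times\langle\beta\rangle$ and $\pi_1(P)$, and they still inject. The other case is symmetric.
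\end{proof}

Let $\Sigma_g^*\subset S^4$ be the connected sum of $g$ copies of $T$. Write $\alpha_i,\beta_i$ for the curves on the $i$-th summand and also for their pushoffs. The complement is a graph of aspherical spaces with injective edge groups, so it is aspherical.

\begin{lemma}[unwrapping]\label{lem:unwrap}
Let $\eta$ be one of $\alpha_i^{\pm1},\beta_i^{\pm1}$, and let $Z\to S^4\setminus\Sigma_g^*$ be the cover with group $\langle\eta^3\rangle$. Then $Z$ has one end. Every compact subset of $Z$ containing the closed lift of $\eta^3$ has a neighborhood that embeds smoothly in $S^1\times S^3$, with that lift going to a generator.
\end{lemma}

\begin{proof}
As $Z$ is a homotopy circle, $H^1_c(Z)\cong H_3(Z)=0$, so $Z$ has one end.

Suppose $g=1$. Consider the cover of $W$ or $W'$ given by the group of an open face $\Phi$. In it, the union of the interior and $\Phi$ is diffeomorphic to $\Phi\times[0,\infty)$. Indeed, either the base or the fiber $P$ has been replaced by $S^1\times[0,\infty)$. The same therefore holds in any cover whose fundamental group is carried by one face.

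Now $Z$ is a tree of such covers, rooted at a piece with interior $S^1\times\R^3$. The group of every other piece is carried by the face that points toward the root. So attaching one more piece does not change the interior, and every compact subset lies in a copy of $S^1\times\R^3$. The same argument applies to the universal cover, with $\R^4$ in place of $S^1\times\R^3$.

For general $g$, the summands are separated by copies of $S^1\times\R^2$ carrying the meridian. These lift to copies of $\R^3$, since $\eta$ is null-homologous. A compact set meets each lift inside a $3$-ball. It therefore lies in a boundary connected sum of one submanifold of $S^1\times\R^3$ and finitely many submanifolds of $\R^4$.
\end{proof}

\begin{definition}
A \emph{marked surface} is obtained from $\Sigma_g^*$ by inserting finitely many markers $(\eta_j,K_{r_j})$, where each $\eta_j$ is homotopic to some $\alpha_i^{\pm1}$ or $\beta_i^{\pm1}$.
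\end{definition}

The group of a marked surface is obtained from the torsion-free group of $\Sigma_g^*$ by amalgamating the groups $\pi_1(E_{r_j})$ along infinite cyclic subgroups. An involution therefore fixes exactly one vertex of the Bass--Serre tree. So the conjugacy classes of involutions correspond bijectively to the markers, and the centralizer of the $j$-th involution is $\pi_1(E_{r_j})$. In particular, a homeomorphism between complements of marked surfaces induces a bijection of markers.

\section{The smooth obstruction}\label{sec:smooth}

\subsection{A mod two invariant}

An \emph{acyclic pair} $(Y,\varphi)$ is a closed connected spin $4$-manifold with a homomorphism $\varphi:\pi_1(Y)\to G$ such that $H^*(Y;\R_\varepsilon)=0$. The signature of $Y$ equals its $\varepsilon$-twisted signature, so it vanishes.

For $k\in\Z/p$ let $V_k=\mathbb H$, with $c,z,x$ acting by $\zeta^k,i,j$. The image lies in $\mathrm{Pin}^-(2)$. The Dirac operator $D_k$ between the real bundles $S^\pm\otimes_{\mathbb H}V_k$ has index zero. The $\mathrm{Pin}^-(2)$-monopole equations \cite{Nak} are
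\begin{equation}\label{eq:SW}
d^*b=0,\qquad d^+b=q(\phi)+\omega,\qquad D_k\phi+b\cdot\phi=0 .
\end{equation}
Here $b\in\Omega^1(Y;i\R_\varepsilon)$, the spinor $\phi$ is a section of $S^+\otimes_{\mathbb H}V_k$, and $\omega\in\Omega^+(Y;i\R_\varepsilon)$ is a perturbation. By acyclicity, the solution set is compact and there is exactly one solution $(b_\omega,0)$ with zero spinor. For generic $\omega$ all solutions are regular. The other solutions then form finitely many pairs $(b,\pm\phi)$. Let $n_k$ be the number of pairs.

A path of real Fredholm operators with invertible ends has a \emph{parity} in $\Z/2$, the generic number of noninvertible operators on it \cite{FPR}. Parity vanishes for complex linear paths. For self-adjoint paths it is the spectral flow modulo two. For Dirac operators it is additive when a manifold is split along a long neck on which the operator is invertible.

We now choose a path relating $D_0$ to $D_k$. Let $G$ act on $S^{11}\subset\mathbb C^6$, with $c$ acting by $\zeta$, $x$ by conjugation, and $z$ trivially. The flat line bundle $L_k$ on $S^{11}/\langle c\rangle$ with holonomy $\zeta^k$ is Real with respect to $x$. In $KR$-theory, $[L_k]-1$ is nilpotent and $[L_k]^p=1$, so $[L_k]-1$ is killed by a power of $p$. Fix a power $m$ of $p$, Real trivializations of the bundles $L_k^{\oplus m}$, and paths of Real unitary connections from the trivial connection to the given flat one.

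The $G$-cover of $Y$ has an equivariant map to $S^{11}$, unique up to homotopy. Twisting by the pulled-back connections gives a path from $(D_0+b_\omega)^{\oplus m}$ to $(D_k+b_\omega)^{\oplus m}$. Let $\pi_k$ be its parity, and define
\[
I_k(Y,\varphi)=n_k+n_0+\pi_k\in\Z/2 .
\]

\begin{lemma}
$I_k(Y,\varphi)$ is independent of the metric, the perturbation and the equivariant map.
\end{lemma}

\begin{proof}
Parity is homotopy invariant, so the map is irrelevant. Join two choices of metric and perturbation by a path, and let $\delta_k$ be the parity of $D_k+b_\omega$ along it. The equations \eqref{eq:SW} define Fredholm maps of index zero, whose zero set over the path is compact.

At each end, normalize the degree so that $(b_\omega,0)$ counts $+1$. The solutions $(b,\pm\phi)$ have equal signs, because $-1$ acts on the determinant line by $(-1)^{\operatorname{ind}D_k}=1$. So the degree is $1+2n_k$ modulo $4$. By homotopy invariance of the degree \cite{FPR}, the degrees at the two ends differ by the factor $(-1)^{\delta_k}$. Hence $n_k$ changes by $\delta_k$ modulo two. Finally $\pi_k$ changes by $m(\delta_k+\delta_0)$, and $m$ is odd.
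\end{proof}

\subsection{The calculation}

Let $\widehat M_r$ and $\widehat E_r$ be the threefold cyclic covers of $M_r$ and $E_r$. Their common fundamental group is that of a circular graph of groups, with three vertex groups $G$ and three edge groups $Q_8$. Call a homomorphism $\varphi$ from it to $G$ \emph{admissible} if it is injective on one vertex group and has image of order $8$ on the other two. By \eqref{eq:group}, there is an admissible $\varphi$ with $\varphi(t^3)=1$.

An admissible $\varphi$ is injective on the edge groups, so $\varepsilon$ is nontrivial on them. Hence $H^0$ and $H^1$ with coefficients in $\R_\varepsilon$ vanish. Duality and $\chi=0$ then show that $(\widehat M_r,\varphi)$ is an acyclic pair.

\begin{lemma}\label{lem:calc}
For any orientation, spin structure and admissible $\varphi$, the function $k\mapsto I_k(\widehat M_r,\varphi)$ determines $\pm r$.
\end{lemma}

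\begin{proof}
The base orbifold of $\widehat M_r$ is formed from three copies of $B_r$ by connected sums at the vertices. It has a metric of positive scalar curvature by the construction of \cite{GL}. Making the fibers short gives an invariant metric of positive scalar curvature on $\widehat M_r$. With $\omega=0$ we then have $n_k=0$, so $I_k=\pi_k$.

The circle action lifts to the twisted spinor bundles. It suffices to check this near $S^3/Q_8$, with the circle acting on $\mathbb H$ from the left and $Q_8$ from the right. In $\mathrm{Spin}(4)=Sp(1)\times Sp(1)$, one period of the circle on the quotient is
\[
(-1,1)=(-1,-1)\cdot(1,-1).
\]
The first factor acts on spinors by $-1$. The second is $h$, which acts on $V_k$ by $-1$. So the product acts trivially.

Choose the map to $S^{11}$ to be circle invariant. On the sections of nonzero weight the operators are complex linear, so these contribute nothing to $\pi_k$. On invariant sections the operator is the twisted Dirac operator of the base, up to a term that tends to zero with the length of the fibers \cite{AB}. Hence $\pi_k$ is the spectral flow of this three-dimensional operator, modulo two. After complexifying, it is computed on the double cover defined by $\varepsilon$.

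Apply the equivariant Atiyah--Patodi--Singer theorem \cite{APS,Don}. The local terms are integrals of Chern--Simons forms of degrees one and three, pulled back from $S^{11}/\langle c\rangle$. These forms are closed, since both ends of the path are flat, and hence they are exact. So the spectral flow is $\pm m\rho_k$, where $\rho_k$ is half the difference of the eta invariants for $V_k$ and $V_0$. This difference is additive under the connected sums above, since their traces have positive scalar curvature. The two summands on which $\varphi$ has image of order $8$ contribute zero. So we may compute $\rho_k$ on the round orbifold $S^3_r/\langle c,z\rangle$. We do this first when $\varphi(c)=c$ on the distinguished vertex group.

An element acting freely on $S^3$ with angles $\theta_1,\theta_2$ has half eta invariant
\[
\pm\frac{1}{(e^{i\theta_1/2}-e^{-i\theta_1/2})(e^{i\theta_2/2}-e^{-i\theta_2/2})}.
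\]
Elements of $\langle z\rangle$ contribute equally to $V_k$ and $V_0$. Write $w^2=\zeta^j$ with $w^p=1$, and sum over the elements $c^j$ and $c^jz$. For a fixed sign $e=\pm1$ we obtain
\[
\pm\rho_k=\frac1{2p}\sum_{w\ne1}\frac{w^{2k}-1}{w^r-w^{-r}}
\left(\frac1{w-w^{-1}}+\frac e{w+w^{-1}}\right)
=\frac1p\sum_{w\ne1}(w^{2k}-1)\Psi(w),
\]
where
\[
\Psi(X)=\frac{X^e}{(X^r-X^{-r})(X^2-X^{-2})}\in\frac{\Z[1/p][X]}{(1+X+\dots+X^{p-1})}.
\]
If $\Psi=\sum\psi_jX^j$, the last sum is $\psi_{-2k}-\psi_0$. A general $\varphi$ only rescales $k$. So the invariants $I_k$ determine $\Psi$ modulo two, up to a substitution $X\mapsto X^b$ with $b\in(\Z/p)^\times$.

The inverse of $\Psi(X^b)$ has a unique representative in $\mathbb F_2[X]/(X^p-1)$ with an even number of terms. Its four distinct exponents are $b(-e\pm r\pm2)$. Their mean is $-be$, which determines $b^2$. The sum of their squared differences from the mean is $4b^2(r^2+4)$, which then determines $r^2$.
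\end{proof}

\begin{lemma}[localization]\label{lem:local}
Let $(Y,\varphi)$ be an acyclic pair. Suppose that $\widehat E_r$ is smoothly embedded in $Y$ and that $\varphi$ restricts to an admissible homomorphism on it. Then $I_k(Y,\varphi)=I_k(\widehat M_r,\varphi)$, for the induced orientation and spin structure.
\end{lemma}

\begin{proof}
Write $Y=\widehat E_r\cup_{S^1\times S^2}C$. Since $t^3$ centralizes $Q_8$, we have $\varphi(t^3)\in\{1,h\}$, so $\varepsilon$ is trivial on $S^1\times S^2$. The Mayer--Vietoris sequence gives
\[
H^*(S^1\times S^2;\R)\cong H^*(\widehat E_r;\R_\varepsilon)\oplus H^*(C;\R_\varepsilon),
\]
and the same holds with $S^1\times B^3$ in place of $C$. Hence $\varepsilon$ is trivial on $C$, the manifold $C$ is a rational homology circle, and $H^1(\widehat E_r;\R_\varepsilon)=0$. In particular, over $C$ the equations \eqref{eq:SW} are the ordinary Seiberg--Witten equations.

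By \cite{GL}, $\widehat E_r$ has a metric of positive scalar curvature that is a product near the boundary. Insert a long neck, and take $\omega$ generic and supported in $C$. We claim that $n_k=0$ once the neck is long enough.

By the compactness theorem for neck stretching \cite[Chapter~4]{Nic}, a sequence of solutions converges modulo gauge to finite energy solutions on the two sides. These have the same flat limit on $S^1\times S^2$, because the cylinder has positive scalar curvature. On $\widehat E_r$ the only finite energy solution is the given flat connection with zero spinor, and this fixes the limit. On $C$, the irreducible solutions with this limit have expected dimension $-1$ modulo gauge, so there are none. The reducible solution is unique, and its Dirac operator has index zero, so it is invertible for generic $\omega$. The Dirac operators on $\widehat E_r$ and on the neck are invertible as well. Hence $D_k+b$ is invertible for all solutions far along the sequence, which proves the claim.

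Choose the map to $S^{11}$ to be locally constant over the neck. Then $\pi_k$ is the sum of a parity on $\widehat E_r$ and a parity on $C$. The second vanishes, since the operators on $C$ are complex linear. So $I_k(Y,\varphi)$ does not depend on $C$, and we may take $C=S^1\times B^3$.
\end{proof}

\begin{proposition}\label{prop:smooth}
Suppose that a diffeomorphism between the complements of two marked surfaces sends a marker with knot $K_{r'}$ to a marker with knot $K_r$. Then $r'=\pm r$.
\end{proposition}

\begin{proof}
Let $(\eta,K_r)$ be the marker on the target surface $\Sigma$, and let $Z$ be the cover in Lemma~\ref{lem:unwrap}. The marker circles lift to a locally finite family of circles and lines in $Z$. One of them, $\tilde\eta$, is the closed lift of $\eta^3$. Replace their neighborhoods by the corresponding cyclic covers of the knot exteriors. This gives a cover $Z'$ of $S^4\setminus\Sigma$ containing a distinguished copy of $\widehat E_r$. An admissible $\varphi$ with $\varphi(t^3)=1$ extends to $\pi_1(Z')$, trivially outside this copy.

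The diffeomorphism embeds $E_{r'}$ in $S^4\setminus\Sigma$. It maps $\pi_1(E_{r'})$ isomorphically onto a conjugate of $\pi_1(E_r)$, since both groups are centralizers of involutions. So one component of the preimage of $E_{r'}$ in $Z'$ is a copy of $\widehat E_{r'}$ with the same fundamental group as $\widehat E_r$. The vertex groups are the maximal finite subgroups, so $\varphi$ is admissible on this copy too.

Choose a compact subset of $Z'$ containing both copies. It involves only finitely many of the circles in $Z$, and compact arcs of finitely many of the lines. Since $Z$ has one end, we can lengthen these arcs and close them up to disjoint circles, outside the relevant compact part of $Z$. Embed that part, together with all the circles, in $S^1\times S^3$ by Lemma~\ref{lem:unwrap}.

Replace $\nu\tilde\eta$ by $\widehat E_r$. This turns $S^1\times S^3$ into $\widehat M_r$. Replace the neighborhoods of the other circles by the appropriate finite cyclic covers of knot exteriors, using covers of large degree for the circles that came from lines. We obtain a closed spin manifold $Y$ containing the chosen compact subset of $Z'$. The homomorphism $\varphi$ extends to $Y$, trivially outside $\widehat E_r$. The later replacements exchange copies of $S^1\times B^3$ for rational homology circles, so $(Y,\varphi)$ is an acyclic pair.

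Both $\widehat E_r$ and $\widehat E_{r'}$ are embedded in $Y$. Lemmas~\ref{lem:local} and~\ref{lem:calc} give $r'=\pm r$.
\end{proof}

\section{The topological equivalence}\label{sec:top}

This section proves the following statement.

\begin{proposition}\label{prop:top}
The manifolds $X_r$ fall into at most $2^{75}$ classes under homeomorphism rel boundary. Hence there are $r,r'$ with $r'\ne\pm r$ such that $E_r$ and $E_{r'}$ are homeomorphic rel boundary.
\end{proposition}

\subsection{Stable diffeomorphisms and cancellation}

Restrict circle-equivariant cohomology to the fixed points. This identifies $H^2(\Omega_r)\cong\pi_2(O_r)$ with
\[
A=\Bigl(\sum_j y_j\Bigr)^\perp\Big/\Bigl(\sum_j y_j\Bigr),
\]
formed in the lattice with orthogonal basis $y_j$ and $y_j\cdot y_j=(-1)^j$. The fixed set is the $G$-set $G/Q_8\sqcup G/Q_8$, with base points $y_0$ and $y_p$. So $A$ is a module over $\Lambda=\Z G$ that is independent of $r$, and so is its hermitian form
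\[
\lambda(v,w)=\sum_{q\in G}(v\cdot qw)\,q .
\]
The form is even, because the coefficients of $1$ and $h$ in $\lambda(v,v)$ both equal the even number $v\cdot v$.

We have $A\otimes\Q=\Q(\zeta)(y_0+y_p)\oplus\Q(\zeta)(y_0-y_p)$, and both summands are isotropic. For $u\in F^\times$, let $U(u)$ be the isometry acting on them by $u$ and $u^{-1}$. It preserves $A$ if $u\in\mathcal O^\times$ and $u\equiv1\pmod2$.

Sort the parameters $r$ according to the following data:
\begin{itemize}
\item the map $\pi_1(\partial X_r)=Q_8*Q_8\to Q_8$, with at most $24^2$ possibilities;
\item the restriction to $\partial X_r$ of a chosen spin structure, with at most $16$ possibilities;
\item the spin bordism class of $X_r$ over $BG$, rel boundary.
\end{itemize}
Signatures vanish and $H_4(G;\Z)=0$, so the last item has at most $|H_2(G;\Z/2)|\,|H_3(G;\Z/2)|=8$ possibilities. This gives fewer than $2^{17}$ classes. Fix one class and a parameter $r_0$ in it.

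By Kreck's theorem \cite[Theorem~2]{Kre}, for each $r$ in this class there is a diffeomorphism
\[
\Phi_r:X_{r_0}\,\#\,n(S^2\times S^2)\longrightarrow X_r\,\#\,n(S^2\times S^2),
\]
rel boundary and inducing the identity of $G$. We use one even $n\ge4$ for all $r$. Extending $\Phi_r$ by the identity to $O_{r_0}$ gives an isometry $\gamma_r$ of $N=A\oplus H(\Lambda^n)$. Let $\Gamma$ be the isometry group of $N$, and let $e_i,f_i$ be the hyperbolic basis.

Given $v_1,\dots,v_n\in A$ and a matrix $\Theta$ with $\Theta+\Theta^*=(\lambda(v_i,v_j))$, the formulas
\begin{equation}\label{eq:transvection}
e_i\mapsto e_i,\qquad w\mapsto w-\sum_i\lambda(w,v_i)e_i\quad(w\in A),\qquad
f_i\mapsto f_i+v_i-\sum_j\Theta_{ij}e_j
\end{equation}
define an isometry. Let $\EU\subset\Gamma$ be generated by these isometries and by their analogues with $e$ and $f$ exchanged. For $a\in GL_n(\Lambda)$, let $d(a)$ act by $a$ on the span of the $e_i$ and dually on the span of the $f_i$. The group $\EU$ contains $d(a)$ when $a$ is elementary. It is normalized by all $d(a)$ and by the isometries of $A$.

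\begin{lemma}\label{lem:cancel}
If $\gamma_{r'}\gamma_r^{-1}\in U\cdot\EU$ for an isometry $U$ of $A$, then $X_r$ and $X_{r'}$ are homeomorphic rel boundary.
\end{lemma}

\begin{proof}
The maps \eqref{eq:transvection} are products of transvections along hyperbolic basis vectors. On a spin manifold these are induced by diffeomorphisms that fix the boundary and $\pi_1$, possibly after further stabilizations on which they act trivially \cite[Theorem~1.5]{CS}, \cite[\S2]{HK}. So we can modify $\Phi_{r'}\Phi_r^{-1}$ to induce $U\oplus1$.

Use the modified map to glue the traces of the two stabilizations. The result is a cobordism rel boundary with $2$- and $3$-handles, whose equivariant intersection matrix is the identity. It is thus an $s$-cobordism. Since $G$ is finite, it is a topological product \cite[Theorem~7.1A]{FQ}.
\end{proof}

We next compute two invariants of $\gamma_r$. The same isometry of $A$ will account for both. Put
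\[
\xi_r=\zeta^{1/(2r)},\qquad k_r=\frac{1+\xi_r}{1-\xi_r},\qquad u_r=\frac{k_r}{k_{r_0}},
\]
with exponents taken in $\Z/p$. Then $u_r\in\mathcal O^\times$ and $u_r\equiv1\pmod 2$.

\subsection{Weights at the fixed points}

Write $\Z_2G=\Z_2Q_8\times\Lambda^\sharp$, and use $\sharp$ for the corresponding summand of the $2$-adic completion of a module. The element $z$ acts trivially on $A$. So $\Gamma$ acts on the Tate cohomology group
\[
\widehat H^0(\langle z\rangle;N^\sharp)=A^\sharp/4A^\sharp .
\]

\begin{lemma}\label{lem:weights}
The isometry $\gamma_r$ acts on $A^\sharp/4A^\sharp$ as $\pm U(u_r)$.
\end{lemma}

\begin{proof}
A $z$-invariant class in $N$ lifts to $\langle z\rangle$-equivariant cohomology. The lift has weights in $\Z/4$ at the points $y_j$, well defined up to a common constant. The weights of a transfer vanish. So we obtain a map $\mathrm{wt}_r:A^\sharp/4\to A^\sharp/4$, and naturality gives $\mathrm{wt}_r\gamma_r=\mathrm{wt}_{r_0}$.

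The arc from $y_j$ to $y_{j+1}$ in the fixed circle of $z$ is covered by an invariant sphere in $\Omega_r$. Its class is $y_j+y_{j+1}$. It has square zero, so $z$ has the same normal weight at its two poles. At $y_j$, the tangent planes of the two adjacent spheres are the eigenspaces of $z\in SU(2)$, with eigenvalues $\pm i$. Hence the normal weights alternate:
\[
\mathrm{wt}_r(y_j+y_{j+1})=\pm(-1)^j(y_j+y_{j+1}).
\]
Let $\mathsf T y_j=y_{j+1}$ and $\iota y_j=(-1)^jy_j$. These operators anticommute, so
\[
\mathrm{wt}_r=\pm(1+\mathsf T)\,\iota\,(1+\mathsf T)^{-1}=\pm\frac{1+\mathsf T}{1-\mathsf T}\,\iota .
\]
Since $cy_j=y_{j+2r}$, the operator $\mathsf T$ acts by $\pm\xi_r$ on $y_0\pm y_p$. So $(1+\mathsf T)/(1-\mathsf T)$ acts there by $k_r^{\pm1}$. The operator $\iota$ exchanges these two vectors. Therefore $\mathrm{wt}_r^{-1}\mathrm{wt}_{r_0}=\pm U(u_r)$.
\end{proof}

\subsection{Spinor norms}

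The algebra $\Q G$ is the product of $\Q^4$, two copies of $M_2(F)$, and two quaternion algebras over totally real fields. The isometry group of $N\otimes\Q$ accordingly has six orthogonal factors and two simply connected factors of type $C$.

The factors $M_2(F)$ correspond to the representations $V_\pm=\Q(\zeta)$, on which $c$ acts by $\zeta$, $x$ by conjugation, and $z$ by $\pm1$. In the $F$-basis $1,\sqrt{-p}$, the group $Q_8$ acts by diagonal sign matrices and the invariant form is $\operatorname{diag}(1,p)$. Put
\[
\mathcal K=F^\times/\Q^\times F^{\times2}.
\]

\begin{lemma}\label{lem:spinor}
For both $V_+$ and $V_-$, the spinor norm of $U(u_r)^{-1}\gamma_r$ is trivial in $\mathcal K$.
\end{lemma}

\begin{proof}
Let $V=V_\pm$, and write $A_V$ and $N_V$ for the associated quadratic spaces over $F$. The space $A_V$ has basis $y_0,y_p$ for $V_+$ and is zero for $V_-$. So we must show that the spinor norm of $\gamma_r$ is $u_r$ for $V_+$ and $1$ for $V_-$.

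\emph{Step 1: a cobordism invariant.}
In this proof all $G$-manifolds are oriented, and $c$ acts freely on them. For such a manifold $M$ put $C(M)=C_*(M)\otimes_GV$. Isotropy groups are conjugate into $Q_8$. So the cells give bases of $C(M)$ that are well defined, and compatible with Poincar\'e duality, up to determinants in $\Q^\times$.

Given a based five-dimensional Poincar\'e complex, choose bases of $H_0,H_1,H_2$ and the dual bases of $H_5,H_4,H_3$. Its torsion then has a well-defined class $\mathfrak s\in\mathcal K$. By duality for torsion \cite{Mil}, the value of $\mathfrak s$ on a boundary is a square times the determinant of a nonsingular skew form. Hence $\mathfrak s$ is a cobordism invariant. The same calculation for a $4$-manifold $Z$ with $C(\partial Z)$ acyclic shows that the determinant of the intersection form on $H_2(Z;V)$ equals the torsion $\tau(\partial Z)$ in $\mathcal K$.

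The circle action gives a based exact sequence
\begin{equation}\label{eq:circle}
0\to C(S^3_r,\{y_j\})[1]\to C(\Omega_r)\to C(S^3_r)\to0 .
\end{equation}
The last term is acyclic, and its torsion cancels against that of the first. So $C(\Omega_r)$ is simply equivalent to $A_V$, placed in degree two. A cobordism $W$ with equally many manifolds $\Omega$ at each end can therefore be closed up algebraically \cite{Ran}, using the identity of $A_V$. Write $\mathfrak s(W)$ for the invariant of the result. It is multiplicative under composition.

Let $W_r$ be the cobordism from $\Omega_{r_0}$ to $\Omega_r$ defined by $\Phi_r$. Its closure is cobordant to the algebraic mapping torus of $\gamma_r$ on $N_V$. For a reflection, the invariant of the mapping torus is the norm of the reflecting vector times the discriminant of $N_V$, which is rational. Hence $\mathfrak s(W_r)$ is the spinor norm of $\gamma_r$.

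\emph{Step 2: odd multiples.}
Let $M$ be a closed $G$-manifold. We claim that for some power $m$ of $p$, the union of $m$ copies of $M$ is cobordant to $m$ copies of $G\times_{Q_8}(M/\langle c\rangle)$. The claim also holds for manifolds and cobordisms with a commuting free circle action whose half-turn is $h$.

Indeed, $M$ is determined by $M/\langle c\rangle$ together with an equivariant map to $\mathcal B=S^\infty/\langle c\rangle$. Here $x$ acts on $\mathcal B$ by conjugation, while $z$ and the circle act trivially. Bordism of such maps is an equivariant homology theory. The fixed set $\mathcal B^x$ is contractible and the reduced homology of $\mathcal B$ is $p$-torsion. So the chain complex of $(\mathcal B,\mathcal B^x)$ is a contractible complex of free $\Z[1/p][\Z/2]$-modules after inverting $p$. The Atiyah--Hirzebruch spectral sequence shows that the reduced bordism groups are $p$-power torsion, which proves the claim.

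The complex of a manifold induced from $Q_8$ is defined over $\Q$, and $m$ is odd. Hence $\mathfrak s=1$ for every closed $G$-manifold of dimension five.

\emph{Step 3: cobordisms with a circle action.}
Let a superscript $b$ denote twisting of the action by the automorphism of $G$ that fixes $Q_8$ and sends $c$ to $c^b$. Twisting changes $\tau$ and $\mathfrak s$ by a Galois automorphism $\sigma$ of $F$, and every $\sigma$ occurs.

Remove balls about the fixed points of $\Omega_r$ and $\Omega_r^b$, and glue the two along their boundaries. The quotient of the result by $\langle c\rangle$ is a double, so it bounds. By Step~2 there is a cobordism $W_r'$ from $m$ copies of $\Omega_r$ to $m$ copies of $\Omega_r^b$ with a circle action. The action is free except along arcs joining corresponding fixed points.

Let $Z$ be the quotient of $W_r'$ by the circle. After discarding closed components and doing surgeries on free orbits, we may assume that $Z$ is connected and simply connected. Then $H_*(Z;V)$ is concentrated in degree two. Apply the analogue of \eqref{eq:circle} to $W_r'$. The closed-up complex has homology $A_V^m\oplus H_2(Z;V)$ in degrees two and three, and its torsion in the natural bases is $1$. The duality pairing is block triangular, and its diagonal blocks are the forms on $A_V^m$ and $H_2(Z;V)$. By Step~1,
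\[
\mathfrak s(W_r')=\tau(S^3_r)\cdot\sigma\tau(S^3_r).
\]

Now glue $W_r'$ and $W_{r_0}'$ to $m$ copies each of $W_r$ and $W_r^b$. The result is closed, so its invariant is $1$. This says that $\mathfrak s(W_r)\tau(S^3_r)\tau(S^3_{r_0})\in\mathcal K$ is Galois invariant. Its $\ell$-th power is then its norm, which is rational. As $\ell$ is odd,
\[
\mathfrak s(W_r)=\tau(S^3_r)\,\tau(S^3_{r_0}).
\]

\emph{Step 4: the torsion of the sphere.}
View $S^3_r$ as the join of its two coordinate circles. Its torsion is the product of their torsions divided by that of the Clifford torus. The action on the second circle does not depend on $r$. Up to a linear automorphism, neither does the action on the torus.

The first circle is fixed by $z$, so it contributes nothing for $V_-$. For $V_+$, its quotient is an interval with stabilizers $Q_8$ and $c^{1/(2r)}Q_8c^{-1/(2r)}$ at the ends. Its contribution is therefore the determinant of the vectors $1$ and $\xi_r$, which is $(\xi_r-\xi_r^{-1})/\sqrt{-p}$ in $\mathcal K$. Finally,
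\[
k_r(\xi_r-\xi_r^{-1})=-(\xi_r^{1/2}+\xi_r^{-1/2})^2 .
\]
So $\mathfrak s(W_r)$ is $u_r$ for $V_+$ and $1$ for $V_-$, as required.
\end{proof}

\subsection{The remaining obstructions}

Let $\Gamma_1\subset\Gamma$ consist of the isometries that act trivially on $A^\sharp/4A^\sharp$ and have determinant one and trivial spinor norm in all six orthogonal factors. Let
\[
\mathcal T=\{U(v^2)\mid v\in\mathcal O^\times,\ v\equiv1\bmod 2\}.
\]
Then $\mathcal T\cdot\EU$ is a subgroup of $\Gamma_1$.

\begin{lemma}\label{lem:index}
The index of $\mathcal T\cdot\EU$ in $\Gamma_1$ is at most $2^{37}$.
\end{lemma}

\begin{proof}
For a prime $q$, define $\EU_q$ in the same way as $\EU$, over $\Z_qG$.

\emph{Step 1: normal form and relations.}
Suppose that the $e$-to-$e$ block $a$ of an isometry is invertible. Multiplying on both sides by generators of $\EU_q$ brings it to the form $U\cdot d(a)$, with $U$ an isometry of $A\otimes\Z_q$.

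Let $J$ be the standard skew matrix. Some element of $\EU_q$ exchanges the spans of the $e_i$ and the $f_i$ by means of $J$. Compose it with \eqref{eq:transvection}, for invertible $\Theta$, and take the normal form. This gives the relation
\begin{equation}\label{eq:relation}
U_\Theta\cdot d(\Theta J^{-1})\in\EU_q,
\qquad
U_\Theta(w)=w-\sum_{i,j}\lambda(w,v_i)(\Theta^{-1})_{ij}v_j .
\end{equation}
Only the class of $\Theta J^{-1}$ in $K_1$ matters here. Below we specify $v_1$, $v_2$ and the first $2\times2$ block of $\Theta$. The other vectors are zero, and the other blocks are those of $J$.

Taking $v_1=v_2=0$ shows that $d(b\bar b)\in\EU_q$ for every unit $b$. All characters of $G$ are real, and $SK_1(\Z_pG)=SK_1(\Z_2Q_8)=0$ \cite{Oli}. So $b$ and $\bar b$ have the same class in $K_1$ of these two rings. Over either ring, $d(a)$ is therefore in $\EU_q$ whenever the class of $a$ is a square.

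Let $q\in\{2,p\}$ and $\gamma\in\Gamma_1$. The form on $A$ and its quadratic refinement vanish modulo the radical of $\Z_qG$. So $\gamma$ reduces to an element of a product of split orthogonal and symplectic groups over finite fields. The conditions on determinants and spinor norms put this reduction in the elementary subgroup. Hence
\begin{equation}\label{eq:normal}
\gamma\in\EU_q\cdot\,U\cdot d(a),\qquad a\equiv1\text{ modulo the radical}.
\end{equation}

\emph{Step 2: the prime $p$.}
In \eqref{eq:normal}, the matrix $a$ lies in a pro-$p$ group, so it is a square and $d(a)\in\EU_p$. The isometry $U$ has determinant one, so $U=U(u)$ for some $u\in\mathcal O_{\mathfrak p}^\times$.

Let $b=\bar b\in\Z_p\langle c\rangle$ have augmentation zero, and let $\nu$ be the sum of the elements of $Q_8$. Apply \eqref{eq:relation} with
\[
v_1=y_0+y_p,\qquad v_2=b(y_0-y_p),\qquad
\Theta=\begin{pmatrix}0&1+2\nu b\\-1&0\end{pmatrix}.
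\]
Then $U_\Theta=U(1+16b)^{-1}$, and $1+2\nu b$ is a square. Thus $U(u)\in\EU_p$ for every $u\equiv1\pmod{\mathfrak p}$. After passing to a subgroup of $\Gamma_1$ of index at most $2$, we may assume that $\gamma\in\EU_p\cdot\,U(u)$ with $u$ a square modulo $\mathfrak p$.

\emph{Step 3: the prime $2$.}
Over the factor $\Z_2Q_8$ the module $A$ vanishes. Let $\mathfrak m$ be the radical of this ring. The binomial series shows that $1+4\mathfrak m$ consists of squares, and this subgroup has index $2^{16}$ in the units. So after passing to a further subgroup of index at most $2^{16}$, we may assume that $\gamma$ lies in $\EU_2$ on this factor.

Now consider $\Lambda^\sharp$. The splitting $\Z[\zeta]\otimes\Z_2=R\times R$ gives an idempotent $\epsilon$ with $\bar\epsilon=x\epsilon x^{-1}=1-\epsilon$. So $\Lambda^\sharp\cong M_2(S)$, where
\[
S=R[z]/(z^4-1).
\]
Isometries of $N^\sharp$ correspond to isometries of the $S$-module $\epsilon N^\sharp$ with the bilinear form $\langle v,w\rangle=\lambda(v,xw)$. This form satisfies $\langle w,v\rangle=h\langle v,w\rangle$. The module is the sum of $H(S^{2n})$ and $\epsilon A^\sharp=R^2$, and on $R^2$ the form is
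\[
(1+z)(1+h)\operatorname{diag}(1,-1).
\]
Relation \eqref{eq:relation} holds over $S$, with $\Theta^*$ replaced by $h\Theta^{\mathsf T}$ and with $J$ built from blocks $\left(\begin{smallmatrix}0&1\\-h&0\end{smallmatrix}\right)$. We regard $a$ as an element of $K_1(S)=S^\times$. As before, $d(a)\in\EU_2$ if $a$ is a square.

For $y\in R$ and $b\in S$, take
\[
v_1=(1,0),\qquad v_2=(0,y),\qquad
\Theta=\begin{pmatrix}1+z&1\\-h&(1-h)b-(1+z)y^2\end{pmatrix}.
\]
The cases $y=0$ and $b=0$ give
\begin{gather}
d\bigl(1-(1+z)(1-h)b\bigr)\in\EU_2,\label{eq:rel1}\\
U\Bigl(\frac{1+2y}{1-2y}\Bigr)\,d(a_y)\in\EU_2,\qquad a_y=1-h(1+z)^2y^2.\label{eq:rel2}
\end{gather}

Since $\gamma$ acts trivially on $A^\sharp/4$, the isometry $U$ in \eqref{eq:normal} is $U(u)$ with $u\equiv1\pmod4$. Every such $u$ occurs in \eqref{eq:rel2}. So $\gamma\in\EU_2\cdot\,d(a)$ for some $a\in S^\times$.

The values of $a$ at $z=\pm1$ are the spinor norms for $V_\pm$, so they are squares. Their square roots agree modulo $2$, and hence come from an element of $S^\times$. After dividing $a$ by a square, we have $a=1+(1-h)b$. By \eqref{eq:rel1}, only the class
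\[
\delta=[b]\in S/(2,1+z)=R/2
\]
now matters.

We compute $\delta$ for $U(v^2)$, where $v=1+2t$. In \eqref{eq:rel2} we have $y=(t+t^2)/(1+2t+2t^2)$. Then $1-4y^2=(1+2t')^2$, with $t'=-t^2/(1+2t+2t^2)$. The element $a_y\,(1+(1+z)t')^{-2}$ equals $1$ at $z=\pm1$. At $z=i$ it is congruent modulo $2(1+i)$ to
\[
1+2(y^2+t'^2)\equiv1+2t^2 .
\]
So $\delta=t^2$, which takes every value in the finite field $R/2$.

By Lemma~\ref{lem:units}, one element of $\mathcal T$ removes both $\delta$ and the residue left in Step~2. Thus a subgroup of $\Gamma_1$ of index at most $2^{17}$ is contained in $\mathcal T\cdot\Gamma_2$, where
\[
\Gamma_2=\Gamma_1\cap\EU_2\cap\EU_p .
\]

\emph{Step 4: from local to global.}
It remains to show that $[\Gamma_2:\EU]\le2^{20}$. Let $\mathbb G$ be the product of the six spin groups and the two groups of type $C$, viewed over $\Q$. Each of its eight factors is simply connected, of rank at least two, over a totally real field. Every element of $\Gamma_2$ lifts to $\mathbb G(\Q)$.

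The generators of $\EU$ form lattices in two opposite unipotent radicals. Their unipotent lifts generate an arithmetic subgroup $\widetilde{\EU}$ \cite{Rag2}. The congruence kernel of each factor is central \cite{Rag1}, and its order is at most the number of roots of unity in the ground field \cite{PR}, which is two. So $\widetilde{\EU}$ has index at most $2^8$ in its congruence closure.

The closure of $\widetilde{\EU}$ in the finite adelic group is the product of the local groups generated by the two unipotent radicals. At a prime not dividing $2p$, the form is unimodular over a separable order, and the local group is the whole stabilizer of the lattice. At each of $2$ and $p$, the local group maps onto $\EU_q$. It has index at most $2^6$ in the preimage of $\EU_q$, because $\Q$ and $F$ each have a single place over $q$. Altogether the index is at most $2^8\cdot2^6\cdot2^6$.
\end{proof}

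\begin{proof}[Proof of Proposition~\ref{prop:top}]
Put $\gamma_r'=U(u_r)^{-1}\gamma_r$. By Lemma~\ref{lem:weights}, it acts on $A^\sharp/4$ by a sign. In each of the four orthogonal factors over $\Q$, its determinant is a sign and its spinor norm lies in $\langle-1,2\rangle$. In each of the two factors over $F$, its spinor norm is rational by Lemma~\ref{lem:spinor}. That norm has even valuation away from $2p$, so it lies in $\langle-1,2,p\rangle$.

Hence the elements $\gamma_r'$ lie in at most $2\cdot8^4\cdot16^2=2^{21}$ right cosets of $\Gamma_1$. By Lemma~\ref{lem:index}, they lie in at most $2^{58}$ right cosets of $\mathcal T\cdot\EU$. If $\gamma_r'$ and $\gamma_{r'}'$ lie in the same coset, Lemma~\ref{lem:cancel} applies.

Including the initial sorting, there are at most $2^{17+58}=2^{75}$ homeomorphism classes. There are more than $2^{85}$ allowed values of $r$ up to sign.
\end{proof}

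\section{Proofs of the main theorems and a consequence}\label{sec:proofs}

Fix $r$ and $r'$ as in Proposition~\ref{prop:top}. From now on, every marker has knot $K_r$ or $K_{r'}$. Changing the knot in a marker does not change the topological pair: there is an orientation-preserving homeomorphism between the two versions that is the identity near the surface.

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
Insert $n$ markers along parallel copies of $\alpha_1$. For $1\le j\le n$, let $\Sigma_j$ be the surface on which exactly $j$ of them have knot $K_{r'}$. These surfaces are related by orientation-preserving homeomorphisms of $S^4$. Such homeomorphisms are isotopic to the identity \cite{FQ}, so the surfaces are topologically isotopic. By Proposition~\ref{prop:smooth}, the number $j$ is a diffeomorphism invariant of the complement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
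List the curves $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ as $\chi_1,\dots,\chi_{2g}$. Insert $2g$ markers along each of the $4g$ oriented loops $\chi_j^{\pm1}$. Let $\Sigma'$ be the surface on which all knots are $K_r$. Let $\Sigma$ be the surface on which, for each $j$ and each sign, exactly $j$ of the markers along $\chi_j^{\pm1}$ have knot $K_{r'}$. Then $\Et(\Sigma)=\Et(\Sigma')$.

The pair $(S^4,\Sigma_g^*)$ has diffeomorphisms that permute its summands. By Lemma~\ref{lem:torus}(ii), it also has diffeomorphisms that rotate any one summand. All of these permute the homotopy classes of the marker circles. Homotopic circles in a $4$-manifold are isotopic, so we may assume that they permute the framed neighborhoods of the markers. They then induce diffeomorphisms of $(S^4,\Sigma')$. Let $\mathcal H\subset\Es(\Sigma')\subset\Et(\Sigma)$ be the subgroup generated by their mapping classes. It induces $2^gg!$ different permutations of the $2g$ unoriented loops $\chi_j$.

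The loop $\chi_j$ is conjugate into the group of a marker exactly when that marker lies along $\chi_j^{\pm1}$. To see this for a marker along a different loop, first map every marker group onto its abelianization. Then map the summands not containing $\chi_j$ onto their abelianizations, and if necessary use Lemma~\ref{lem:torus}(iii). This kills the group of the given marker, while $\chi_j$ keeps infinite order.

So $\chi_j$ is conjugate into the groups of exactly $2j$ markers with knot $K_{r'}$. By Proposition~\ref{prop:smooth}, every diffeomorphism of $(S^4,\Sigma)$ preserves this count. Hence $\mathcal H\cap\Es(\Sigma)$ induces only the trivial permutation, and
\[
[\Et(\Sigma):\Es(\Sigma)]\ge2^gg!.
\]

Let $g=1$. By Lemma~\ref{lem:torus}(iii), the loop $\alpha^i\beta^j$ is conjugate into a marker group only if $i=0$ or $j=0$. So every class in $\Et(\Sigma)$ permutes $\{\alpha^{\pm1},\beta^{\pm1}\}$, and $\Et(\Sigma)$ is the cyclic group generated by the rotation. The rotation is not in $\Es(\Sigma)$, as just shown. Its square sends $\chi_j$ to $\chi_j^{-1}$, and these two loops carry the same knots. So the square is in $\Es(\Sigma)$.
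\end{proof}

\begin{corollary}
The smooth extendable subgroup of a surface in $S^4$ is not determined by the topological isotopy class of the surface, even as an abstract group.
\end{corollary}

\begin{proof}
For $g=1$, the tori $\Sigma$ and $\Sigma'$ above are topologically isotopic. We have $\Es(\Sigma)\cong\Z/2$ and $\Es(\Sigma')\cong\Z/4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Akb} S.~Akbulut, \emph{Nash homotopy spheres are standard}, Proceedings of the G\"okova Geometry-Topology Conference 2010, 135--144.

\bibitem{AB} B.~Ammann and C.~B\"ar, \emph{The Dirac operator on nilmanifolds and collapsing circle bundles}, Ann. Global Anal. Geom. 16 (1998).

\bibitem{APS} M.~Atiyah, V.~Patodi and I.~Singer, \emph{Spectral asymmetry and Riemannian geometry I--III}, Math. Proc. Cambridge Philos. Soc. 77--79 (1975--76).

\bibitem{Bar} D.~Baraglia, \emph{Exotic embedded surfaces and involutions from Real Seiberg--Witten theory}, arXiv:2504.00281.

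\bibitem{K3} R.~\.I.~Baykur, R.~Kirby and D.~Ruberman (eds.), \emph{K3: A new problem list in low-dimensional topology}.

\bibitem{BS} R.~\.I.~Baykur and N.~Sunukjian, \emph{Exotic knottings and symmetries of surfaces in 4-manifolds}, arXiv:2607.27751.

\bibitem{BG} B.~Botvinnik and P.~Gilkey, \emph{Metrics of positive scalar curvature on spherical space forms}, Canad. J. Math. 48 (1996).

\bibitem{CS} S.~Cappell and J.~Shaneson, \emph{On four dimensional surgery and applications}, Comment. Math. Helv. 46 (1971).

\bibitem{Don} H.~Donnelly, \emph{Eta invariants for $G$-spaces}, Indiana Univ. Math. J. 27 (1978).

\bibitem{Est} D.~Estes, \emph{On the parity of the class number of the field of $q$-th roots of unity}, Rocky Mountain J. Math. 19 (1989).

\bibitem{FKV} S.~Finashin, M.~Kreck and O.~Viro, \emph{Nondiffeomorphic but homeomorphic knottings of surfaces in the 4-sphere}, Lecture Notes in Math. 1346, Springer, 1988.

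\bibitem{FS} R.~Fintushel and R.~Stern, \emph{Surfaces in 4-manifolds}, Math. Res. Lett. 4 (1997).

\bibitem{FPR} P.~Fitzpatrick, J.~Pejsachowicz and P.~Rabier, \emph{The degree of proper $C^2$ Fredholm mappings I}, J. Reine Angew. Math. 427 (1992).

\bibitem{FQ} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Univ. Press, 1990.

\bibitem{Gor} C.~McA.~Gordon, \emph{Knots in the 4-sphere}, Comment. Math. Helv. 51 (1976).

\bibitem{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem{HK} I.~Hambleton and M.~Kreck, \emph{Cancellation of hyperbolic forms and topological four-manifolds}, J. Reine Angew. Math. 443 (1993).

\bibitem{Hir} S.~Hirose, \emph{On diffeomorphisms over surfaces trivially embedded in the 4-sphere}, Algebr. Geom. Topol. 2 (2002).

\bibitem{Kre} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).

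\bibitem{LP} F.~Laudenbach and V.~Po\'enaru, \emph{A note on 4-dimensional handlebodies}, Bull. Soc. Math. France 100 (1972).

\bibitem{Mil} J.~Milnor, \emph{A duality theorem for Reidemeister torsion}, Ann. of Math. 76 (1962).

\bibitem{Miy} J.~Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem{Mon} J.~M.~Montesinos, \emph{On twins in the four-sphere I}, Quart. J. Math. Oxford 34 (1983).

\bibitem{Nak} N.~Nakamura, \emph{$\mathrm{Pin}^-(2)$-monopole equations and intersection forms with local coefficients of four-manifolds}, Math. Ann. 357 (2013).

\bibitem{Nash} D.~Nash, \emph{New homotopy 4-spheres}, Pacific J. Math. 256 (2012).

\bibitem{Nic} L.~Nicolaescu, \emph{Notes on Seiberg--Witten theory}, Amer. Math. Soc., 2000.

\bibitem{Niu1} W.~Niu, \emph{Extendable mapping classes of knotted surfaces obtained by rim surgery in $S^4$}, arXiv:2605.31383.

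\bibitem{Niu2} W.~Niu, \emph{Embedded surfaces with trivial extendable mapping class groups in simply connected 4-manifolds}, arXiv:2608.01504.

\bibitem{Oli} R.~Oliver, \emph{Whitehead groups of finite groups}, Cambridge Univ. Press, 1988.

\bibitem{OAI} OpenAI, \emph{A smoothly knotted two-sphere with infinite cyclic knot group}, preprint, 2026, as cited in R.~Torres, arXiv:2607.15062.

\bibitem{Pao} P.~S.~Pao, \emph{The topological structure of 4-manifolds with effective torus actions I}, Trans. Amer. Math. Soc. 227 (1977).

\bibitem{PR} G.~Prasad and A.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).

\bibitem{Rag1} M.~S.~Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976).

\bibitem{Rag2} M.~S.~Raghunathan, \emph{A note on generators for arithmetic subgroups of algebraic groups}, Pacific J. Math. 152 (1992).

\bibitem{Ran} A.~Ranicki, \emph{The algebraic theory of surgery I, II}, Proc. London Math. Soc. 40 (1980).

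\bibitem{Wei} E.~Weisstein, \emph{Cunningham chain}, MathWorld, \url{https://mathworld.wolfram.com/CunninghamChain.html}.

\bibitem{Zee} E.~C.~Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. 115 (1965).

\bibitem{Asp} \emph{Surface knots in $S^4$ with aspherical complements}, arXiv:2612.07915.

\end{thebibliography}

\end{document}
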